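\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\ex}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}

\title{Pathwise conformal welding and regularity of SLE loops in $(t,\kappa)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\kappa<4$, an SLE$_\kappa$ loop can be obtained by welding two discs along the multiplicative chaos measures of two free fields. Keeping the fields fixed couples all values of $\kappa$. We show that almost surely this construction works for all $\kappa\in[0,4)$ at once, and that the loops are jointly H\"older continuous in $(t,\kappa)$. For the coupling by a common Brownian driver, Friz, Tran and Yuan (2021) proved such a statement for $\kappa<8/3$. Our result is in fact pathwise. There is a set of fields of full measure \emph{any} two of whose elements can be welded, with arbitrary subcritical parameters on the two sides and after any bi-Lipschitz change of the gluing, and the curve depends H\"older continuously on the parameters and the gluing. In particular the two fields may be arbitrarily dependent. The proof rests on a deterministic welding and stability theorem, under a multi-point H\"older condition imposed on each side separately.
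\end{abstract}

\tableofcontents

\section{Introduction}

Schramm--Loewner evolution (SLE) is a family of random planar curves indexed by $\kappa\ge0$. Its constructions treat one value of $\kappa$ at a time, and discard a null set that depends on $\kappa$. One would like to know whether a single sample of the underlying noise produces all the curves, whether they move continuously with $\kappa$, and, more ambitiously, whether there is a deterministic mechanism that turns the noise into a curve in a stable way.

For the Loewner equation driven by $\sqrt\kappa B$ \cite{RS05}, simultaneous existence and continuity were proved for $\kappa<8(2-\sqrt3)$ in \cite{JVRW14} and for $\kappa<8/3$ in \cite{FTY21}. For $\kappa\le4$ the associated welding homeomorphisms are known to be continuous in $\kappa$ \cite{BMS20}, but a curve is not in general a continuous function of its welding homeomorphism.

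In this paper we answer the three questions, for all $\kappa<4$, for the other canonical construction of SLE, which is conformal welding. Write $\TT=\RR/\mathbb Z$ and $e(x)=e^{2\pi ix}$. All homeomorphisms of $\TT$ preserve orientation. A \emph{welding} of a pair of homeomorphisms $(\phi_1,\phi_2)$ is a Jordan curve $\eta\colon\TT\to\CC$, together with conformal maps $f$ and $g$ from $\DD$ and $\DD^*=\{|z|>1\}$ onto its inside and outside, such that
\[
f\circ e=\eta\circ\phi_1,\qquad g\circ e=\eta\circ\phi_2,\qquad g(z)=z+O(1/z)\ \text{ at }\infty .
\]
Let $h$ be the free field on $\TT$, with covariance $-2\ln|e(x)-e(y)|$. For $\gamma\in[0,2)$ let
\[
\mu^h_\gamma=\lim_{\eps\to0}\eps^{\gamma^2/4}e^{\gamma h_\eps/2}\,dx,\qquad \phi^h_\gamma(x)=\mu_\gamma^h([0,x])/\mu_\gamma^h(\TT).
\]
We use the version of this Gaussian multiplicative chaos (GMC) that is weakly continuous in $\gamma$ (Lemma~\ref{le:gmc}).

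Let $h_1,h_2$ be independent free fields and $\theta\in\TT$ an independent uniform variable. For fixed $\kappa\in(0,4)$, the pair $(\phi^{h_1}_{\sqrt\kappa},\,\phi^{h_2}_{\sqrt\kappa}+\theta)$ almost surely has a welding, and the law of the loop $(\eta-f(0))/f'(0)$ is equivalent to the SLE$_\kappa$ loop measure on loops around $0$ of unit conformal radius. This goes back to Sheffield \cite{She16} and Ang, Holden and Sun \cite{AHS23}; for the present formulation see \cite{FS25}, and for another approach \cite{BJ25}. We use this fact only to name the curves.

\begin{theorem}\label{thm:sle}
Almost surely, the pair $(\phi^{h_1}_{\sqrt\kappa},\,\phi^{h_2}_{\sqrt\kappa}+\theta)$ has a unique welding $\eta^\kappa$ for all $\kappa\in[0,4)$. For every $\kappa_+<4$ there are deterministic $\beta>0$, $p<2$ and a finite random variable $C$ such that
\[
|\eta^\kappa(t)-\eta^{\tilde\kappa}(s)|\le C\big(|t-s|^\beta+|\kappa-\tilde\kappa|^\beta\big),\qquad
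\|\eta^\kappa-\eta^{\tilde\kappa}\|_{p\text{-var}}\le C|\kappa-\tilde\kappa|^\beta
\]
for all $s,t\in\TT$ and $\kappa,\tilde\kappa\in[0,\kappa_+]$.
\end{theorem}

The parameter $t$ is normalised quantum length. The coupling differs from that of \cite{JVRW14,FTY21}, and we make no claim about the chains driven by $\sqrt\kappa B$. Theorem~\ref{thm:sle} is a special case of the following statement, in which the null set is removed from each field separately.

\begin{theorem}\label{thm:pathwise}
There is a set $\mathcal H$ of full measure for the free field with the following property. For all $h_1,h_2\in\mathcal H$, all $\gamma_1,\gamma_2\in[0,2)$ and every bi-Lipschitz homeomorphism $\omega$ of $\TT$, the pair $(\phi^{h_1}_{\gamma_1},\,\omega\circ\phi^{h_2}_{\gamma_2})$ has a unique welding $(\eta,f,g)$.

Given $\gamma_+<2$ and $\Lambda\ge1$, there are $\beta>0$ and $p<2$ depending only on $\gamma_+,\Lambda$, and $C<\infty$ depending also on $h_1,h_2$, for which the following holds. If the parameters are at most $\gamma_+$ and the bi-Lipschitz constants at most $\Lambda$, then $\eta,f,g$ are $\beta$-H\"older with constant $C$, and
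\[
\|\eta-\tilde\eta\|_{C^\beta}+\|\eta-\tilde\eta\|_{p\text{-var}}\le C\big(|\gamma_1-\tilde\gamma_1|+|\gamma_2-\tilde\gamma_2|+\|\omega-\tilde\omega\|_\infty\big)^\beta .
\]
\end{theorem}

Here the norm of $C^\beta$ includes the supremum norm.

The analytic study of random weldings began with Astala, Jones, Kupiainen and Saksman \cite{AJKS11}. They welded a subcritical GMC to Lebesgue measure, and also treated $\phi_1\circ\phi_2^{-1}$ for independent $\phi_i$. The composition $\phi_2^{-1}\circ\phi_1$, which is the one that yields SLE, was treated for independent fields and sufficiently small parameters by Kupiainen, McAuley and Saksman \cite{KMS23} (with arbitrary rotations) and by Binder and Kojar \cite{BK23}. Besides covering the whole subcritical range, Theorem~\ref{thm:pathwise} differs from the results on $\phi_2^{-1}\circ\phi_1$ in three respects:\\
(i) the fields may be coupled in any way, for instance $h_2$ may be $h_1$ or its reflection;\\
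(ii) it holds simultaneously for all parameters and for an infinite-dimensional family of gluings;\\
(iii) the curve depends on these data in a H\"older continuous way.

The main new ingredient is deterministic. H\"older continuity of $\phi_i$ and $\phi_i^{-1}$ does not imply that a welding exists \cite{Oik61}. We replace it by a version for several arcs at once. If $I_1,\dots,I_k$ are well separated arcs with gaps $G_1,\dots,G_k$, we ask, roughly, that
\begin{equation}\label{eq:informal}
\prod_{j}\frac{|\phi(I_j)|}{|\phi(G_j)|}\le A^k\prod_j\Big(\frac{|I_j|}{|G_j|}\Big)^\alpha ,
\end{equation}
and we add an averaged doubling condition. Theorem~\ref{thm:det} says that any two such maps can be welded, and that the curve is a H\"older continuous function of the two maps. The second ingredient, Proposition~\ref{prop:gmc}, is that subcritical GMC satisfies these conditions uniformly in $\gamma$.

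Let us indicate why passing from one parameter to all of them needs a new idea. In \cite{KMS23}, points are surrounded by annuli made of two half-annuli, one in each disc. This breaks down at scales where one disc has a bottleneck, that is, two short boundary arcs which are conformally close but far apart in quantum length. Changing $\kappa$ slides the two sides against each other, so we must allow the bottlenecks to line up unfavourably. Heuristically, for $\kappa$ near $4$ they then spoil every scale. We therefore follow each bottleneck to its far end, then follow the bottlenecks of the other disc that we find there, and so on. (Chains of linked arcs were used by Lin and Rohde to weld the Brownian lamination, see \cite{Lin19}.) The key step is a count of Euler characteristic type. By \eqref{eq:informal}, each side is responsible for strictly less than half of this exploration, which forces its size to be linear in the number of scales.

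Our results stop short of $\kappa=4$. There a welding exists \cite{HP21}, but the conformal maps are not H\"older continuous \cite{KMSc21}, so Theorem~\ref{thm:pathwise} cannot hold as stated. We do not address continuity of $\eta^\kappa$ at $\kappa=4$, and our exponents are not optimal.

\section{A welding theorem for multi-point H\"older maps}\label{sec:det}

In this section $\log=\log_2$. For an arc $I\subset\TT$, let $\lambda I$ be the concentric arc of length $\min(\lambda|I|,1)$. Given a homeomorphism $\phi$, put
\[
\mu(I)=|\phi(I)|,\qquad m_\delta(G)=\min\{\mu(J): J\subset3G\text{ an arc},\ |J|=\delta|G|\}.
\]

A \emph{$\delta$-configuration} of size $k$ is a partition of $\TT$ into consecutive arcs $I_1,G_1,\dots,I_k,G_k$ with $\delta|I_j|\le\min(|G_{j-1}|,|G_j|)$, indices being taken modulo $k$. We call it \emph{separated} if this holds with $\delta=1$. Its \emph{length} is
\[
L=\sum_j\log\frac{|G_j|}{|I_j|}=\sum_j\log\frac{|G_{j-1}|}{|I_j|}.
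\]
A \emph{tree} is a finite set $\tau$ of dyadic arcs that contains $\TT$ and is closed under taking parents. Its leaves are the children of elements of $\tau$ that are not in $\tau$. They form a partition $\partial\tau$ of $\TT$. The tree is \emph{balanced} if the lengths of adjacent leaves differ by a factor of at most $2$.

\begin{definition}
The map $\phi$ is \emph{multi-point H\"older}, with data $\alpha\in(0,1)$ and $(A_\delta)$, $(a_\delta)$, if for every $\delta\in(0,\frac12]$, every $\delta$-configuration and every balanced tree,
\begin{align}
\sum_{j=1}^k\log\frac{m_\delta(G_j)}{\mu(I_j)}&\ge\alpha L-A_\delta k-a_\delta,\tag{M1}\label{M1}\\
\sum_{I\in\partial\tau}\log\mu(I)&\le\sum_{B\in\tau}\log m_\delta(B)+A_\delta|\tau|+a_\delta.\tag{M2}\label{M2}
\end{align}
\end{definition}

Throughout this section, positive constants $c,C$ depend only on $\alpha$ and $(A_\delta)$, whereas $c',C'$ may also depend on $(a_\delta)$. Subscripts indicate further dependence.

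\begin{theorem}\label{thm:det}
If $\phi_1,\phi_2$ are multi-point H\"older, then $(\phi_1,\phi_2)$ has a unique welding $(\eta,f,g)$. There are $\beta>0$ and $p<2$, depending only on $\alpha$ and $(A_\delta)$, such that $\eta,f,g$ are $\beta$-H\"older with constant $C'$, and such that for any other pair with the same data,
\[
\|\eta-\tilde\eta\|_{C^\beta}+\|\eta-\tilde\eta\|_{p\text{-var}}\le C'\max_{i=1,2}\|\phi_i-\tilde\phi_i\|_\infty^\beta .
\]
\end{theorem}

\subsection{Estimates for one side}

Let $\phi$ be multi-point H\"older. For a cyclic sequence of positive numbers write $\TV(x_j)=\sum_j|\log(x_j/x_{j+1})|$.

\begin{lemma}\label{le:tv}
Every separated configuration satisfies $\TV(\mu(I_j))\le C(L+k)+C'$. Every arc satisfies $c'|I|^C\le\mu(I)\le C'|I|^\alpha$.
\end{lemma}

\begin{proof}
Cut each gap into thirds. Halve each outer third repeatedly towards the neighbouring $I_j$, until the last piece is no longer than that neighbour. Bisecting the middle third if necessary, we may assume that each gap has an odd number of pieces. We obtain a partition $H_1,\dots,H_{2l}$ that contains all $I_j$, has $l\le C(L+k)$, and in which adjacent lengths differ by a factor of at most $4$.

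Apply \eqref{M1} with $\delta=1/4$, once with the odd and once with the even arcs as gaps, and add. The two lengths cancel, so
\[
\sum_j\log\frac{\mu(H_j)}{m_{1/4}(H_j)}\le Cl+C'.
\]
Since $m_{1/4}(H_j)\le\mu(H_{j'})$ for $|j-j'|\le1$, this gives $\TV(\mu(H_j))\le Cl+C'$, and the first claim follows.

Now take $k=1$. Some $H_j$ has mass at least $1/(2l)$, which gives the lower bound on $\mu(I)$. The upper bound is \eqref{M1}.
\end{proof}

The next lemma removes the separation assumption from \eqref{M1}.

\begin{lemma}\label{le:gain}
There is $c_0\in(0,\frac12]$, depending only on $\alpha$ and $(A_\delta)$, with the following property. For any disjoint arcs $H_1,\dots,H_k$ in cyclic order, $k\ge2$, there are arcs $G_j$ running from a point of $H_j$ to a point of $H_{j+1}$ such that, for all $\delta\in(0,\frac12]$,
\[
\sum_j\log\frac{m_\delta(G_j)}{\mu(H_j)}\ge c_0\TV(\mu(H_j))-C_\delta k-C'_\delta .
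\]
\end{lemma}

\begin{proof}
The interior of $H_j$ is the union, over $l\ge2$, of two arcs whose length and whose distance from $\partial H_j$ both equal $2^{-l}|H_j|$. One of these, say $I_j$ with index $l_j$, has $\mu(I_j)\ge\mu(H_j)/(2l_j^2)$. The arcs $I_j$ and their gaps $G_j$ form a separated configuration. Since $|H_j|\le3\max(|G_{j-1}|,|G_j|)$, we have $\sum l_j\le2L+2k$. Hence
\[
0\le\sum_j\log\frac{\mu(H_j)}{\mu(I_j)}\le\frac\alpha2L+Ck .
\]
By \eqref{M1}, the sum in the statement is at least $\frac\alpha2L-C_\delta k-C'_\delta$. By Lemma~\ref{le:tv}, $\TV(\mu(H_j))\le C(L+k)+C'$.
\end{proof}

\begin{lemma}\label{le:count}
Let $w\colon\TT\to(0,1]$ be $1$-Lipschitz, and let $\rho(I)=\int_{\phi(I)}ds/w(s)$. Then, summing over all dyadic arcs,
\[
\sum_B\min(1,\rho(3B))^2\le C\rho(\TT)+C'.
\]
\end{lemma}

\begin{proof}
It suffices to show that for each $l\ge0$ at most $C2^l\rho(\TT)+C'$ dyadic arcs have $\rho(3B)\ge2^{-l}$. Cut $\TT$ into $k=\lceil2^{l+4}\rho(\TT)\rceil$ arcs $H_j$ of equal $\rho$-mass. The oscillation of $\ln w\circ\phi$ on an arc is at most its $\rho$-mass, so the $\mu$-masses of adjacent $H_j$ differ by a factor of at most $2$.

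Order the $H_j$ by length, breaking ties arbitrarily. The local minima, with the gaps between them, form a separated configuration, and $\TV(|H_j|)\le2L$. A gap $G$ made of $n$ arcs and preceded by the local minimum $I$ has $m_{1/2}(G)\le\mu(G)\le2^{n+1}\mu(I)$. So \eqref{M1} gives $\TV(|H_j|)\le Ck+C'$.

Given $n\ge0$, call $H_j$ short if $|H_j|\le3\cdot2^{-n}$, and let $r_n$ be the number of short arcs followed by one that is not short. If $|B|=2^{-n}$ and $\rho(3B)\ge2^{-l}$, then $3B$ contains a short arc. The number of such $B$ is therefore at most $C(r_n+2^n\sum_{\text{short}}|H_j|)$. Summing over $n$ gives at most $C(\TV(|H_j|)+k)$.
\end{proof}

\subsection{A capacity estimate}

For a function $v$ on $\TT$, let $\En(v)$ be the Dirichlet integral of its harmonic extension to $\DD$. By Douglas' formula,
\begin{equation}\label{eq:douglas}
\En(v)=\frac1\pi\int_0^\infty\int_\TT|v(x+t)-v(x)|^2\,dx\,\frac{dt}{t^2}.
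\end{equation}
Write $B\sim B'$ if the dyadic arcs $B,B'$ are parent and child, or are adjacent and of equal length. For continuous $v$ and any points $x_B\in B$,
\begin{equation}\label{eq:trace}
\En(v)\le C\sum_{B\sim B'}|v(x_B)-v(x_{B'})|^2 .
\end{equation}
To see this, work on the half-cylinder $\TT\times(0,\infty)$. Put the value $v(x_B)$ at the upper left corner of the box $B\times[|B|/2,|B|]$, interpolate affinely on a fixed triangulation of these boxes, extend by a constant above height $1$, and use Dirichlet's principle.

Let $\phi_1,\phi_2$ be multi-point H\"older, and write $Z(s,r)=[s-r,s+r]$. We construct a cut-off function that has small energy on both sides.

\begin{proposition}\label{prop:cap}
For every $q\in\TT$ and every integer $N\ge C'$ there is a Lipschitz function $u\colon\TT\to[0,1]$ such that $u=1$ on $Z(q,2^{-N})$, $\int u\circ\phi_2\le1/10$, and
\[
\En(u\circ\phi_1)+\En(u\circ\phi_2)\le C/N .
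\]
\end{proposition}

\begin{proof}
\textbf{Step 1. The exploration.} Call two arcs \emph{$i$-linked} if their preimages $Y,Y'$ under $\phi_i$ satisfy $\dist(Y,Y')\le2\min(|Y|,|Y'|)$. This property persists when the arcs are enlarged. Let $R=\lceil20/c_0\rceil$, and let $K\ge4$ be an integer to be chosen in Step 2.

We construct points $q_j$, with radii $\eps_j$ and spacings $d_j=\dist(q_j,\{q_1,\dots,q_{j-1}\})$. Start with $q_1=q$, $\eps_1=2^{-N}$ and $d_1=1$. For $n=N,N-1,\dots,1$, in this order, repeat the following for as long as possible.
\begin{quote}
Suppose that fewer than $R$ of the current points have $d_j>2^{-n}$. Suppose also that there is a point $s$, at distance more than $2^{K-n}$ from all current points, such that $Z(s,2^{-n})$ is $i$-linked to some $Z(q_l,2^{-n})$. Then append $s$ to the list, with radius $2^{-n}$ and \emph{type} $i$.
\end{quote}
Let $k$ be the final number of points. The radii are non-decreasing, and
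\begin{equation}\label{eq:sep}
\dist(q_j,q_l)>2^K\max(\eps_j,\eps_l)\qquad(j\ne l).
\end{equation}
Call $j$ \emph{active} at level $n$ if $\eps_j\le2^{-n}<d_j$, and let $v_n$ be the number of active indices. By construction $1\le v_n\le R$ for $1\le n\le N$. Call the level \emph{closed} if $v_n<R$. With $V=\sum_j\log(d_j/\eps_j)$ we have
\begin{equation}\label{eq:V}
V\le\sum_{n=1}^Nv_n\le V+k,\qquad k\le1+V/K .
\end{equation}
If $2^{-n}<d_j\le2^{1-n}$, then $j$ is active at level $n$. Consequently, for every $n\ge1$,
\begin{equation}\label{eq:sigma}
\sigma_n:=\sum_{j:\,d_j\le2^{-n}}d_j\le2R\,2^{-n}.
\end{equation}
Passing repeatedly to a nearest earlier point, we see that every $q_l$ with $\eps_l\le2^{-n}$ is within distance $\sigma_n$ of a point $q_j$, $j\le l$, that is active at level $n$.

\medskip
\textbf{Step 2. At least $3N/4$ levels are closed.} We may assume $k\ge2$. Let $\ell_j^+$ and $\ell_j^-$ be the lengths of the gaps of $\{q_1,\dots,q_k\}$ to the right and to the left of $q_j$. Inserting $q_j$ multiplies the product of all gap lengths by a factor in $[d_j/2,d_j]$. Therefore
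\begin{equation}\label{eq:gaps}
V-k\le\sum_j\log(\ell_j^+/\eps_j)=\sum_j\log(\ell_j^-/\eps_j)\le V .
\end{equation}

Fix a side $i$, let $\mu$ and $m_\delta$ refer to $\phi_i$, and take $\delta=1/(6R)$. By \eqref{eq:sep}, the arcs $Z(q_j,\eps_j)$ and the middle thirds of the gaps are disjoint. Apply Lemma~\ref{le:gain} to their $2k$ preimages under $\phi_i$. We get arcs $\Gamma_j^\pm$ such that $\phi_i(\Gamma_j^\pm)$ connects $Z(q_j,\eps_j)$ with the middle third of the gap on its right, respectively left. In particular $m_\delta(\Gamma_j^\pm)\le\ell_j^\pm$. By \eqref{eq:gaps}, the term $\TV$ in the lemma is at least $2V-Ck$, and its conclusion becomes
\begin{equation}\label{eq:half}
\sum_{j,\pm}\log\frac{\ell_j^\pm}{m_\delta(\Gamma_j^\pm)}\le(1-2c_0)V+Ck+C'.
\end{equation}
The constants here do not depend on $K$.

Call a level $n$ \emph{regular} if no $d_j$ lies in $(2^{-n}/(4R),\,16\cdot2^{-n}]$. At most $Ck$ levels are not regular. Let $e_{i,n}$ be the number of indices $j\ge2$ of type $i$ that are active at level $n$, so that $e_{1,n}+e_{2,n}=v_n-1$.

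\emph{Claim.} At a regular level $n$, at least $2e_{i,n}$ pairs $(j,\pm)$ satisfy
\begin{equation}\label{eq:thin}
m_\delta(\Gamma_j^\pm)\le4\cdot2^{-n}<\ell_j^\pm .
\end{equation}

By regularity and \eqref{eq:sigma}, $\sigma_n\le2^{-n}$. So the points with radius at most $2^{-n}$ fall into clusters, each lying within $2^{-n}$ of one active point, which is its earliest member. Active points are more than $16\cdot2^{-n}$ apart, and \eqref{eq:sep} applies to the points of larger radius. Hence the gaps on both sides of a cluster are longer than $14\cdot2^{-n}$.

For active $j$ put $Y_j=\phi_i^{-1}Z(q_j,2^{1-n})$, so that $\mu(Y_j)=4\cdot2^{-n}$. If $j$ has type $i$, then $q_j$ was linked to a point in the cluster of some active $j'<j$. Thus $\dist(Y_j,Y_{j'})\le2\min(|Y_j|,|Y_{j'}|)$. Joining each such $j$ to $j'$ gives a forest with $e_{i,n}$ edges on the active indices. Lift the arcs of each component of this forest to intervals in $\RR$, in such a way that the distance bound still holds along each edge.

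Let $j$ be a vertex whose interval is not the rightmost one in its lifted component. There are $e_{i,n}$ such vertices. Let $q_l$ be the rightmost point in the cluster of $j$, and lift $\Gamma_l^+$ to $[z,z+r]$ with $z\in Y_j$. The forest contains a path of fewer than $R$ edges from $Y_j$ to an interval further to the right. That interval lies to the right of $z+r$, since $\phi_i(\Gamma_l^+)$ ends in the middle third of a gap longer than $14\cdot2^{-n}$.

Suppose that all intervals of the path that meet $[z-r/2,z+r/2]$ were shorter than $\delta r$. Then each step would advance by less than $3\delta r$. As $3R\delta=1/2$, all intervals of the path would meet $[z-r/2,z+r/2]$, a contradiction. So one of them contains an interval of length $\delta r$ inside $[z-r,z+r]$. This proves \eqref{eq:thin} for $(l,+)$. The symmetric argument gives $e_{i,n}$ pairs $(l,-)$, and the claim follows.

A given pair satisfies \eqref{eq:thin} for at most $1+\log(\ell_j^\pm/m_\delta(\Gamma_j^\pm))$ levels. So \eqref{eq:half} gives, for $i=1,2$,
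\[
\sum_{n\text{ regular}}e_{i,n}\le\big(\tfrac12-c_0\big)V+Ck+C' .
\]
Adding the two inequalities and using \eqref{eq:V}, we get
\[
V\le\sum_nv_n\le N+(1-2c_0)V+CV/K+C'.
\]
Now fix $K\ge C/c_0$. For $N\ge C'$ we obtain $V\le2N/c_0$, and hence $\sum v_n\le5N/c_0$. By the choice of $R$, at most $N/4$ levels have $v_n=R$.

\medskip
\textbf{Step 3. The energy at closed levels.} Define the $1$-Lipschitz function
\[
w(s)=\min_j\max\big(\eps_j,\dist(s,q_j)\big)\in[2^{-N},\tfrac12].
\]
By \eqref{eq:sigma},
\begin{equation}\label{eq:cover}
\{w\le2^{-n}\}\text{ is covered by $R$ arcs of length at most }6R\,2^{-n}.
\end{equation}
It follows that $\int ds/w\le CN$, and that every arc $Z$ contains a point at which $w\ge c|Z|$. With $\chi(t)=(t\vee0)\wedge1$, put
\[
u_n=\chi(\log(1/w)-n),\qquad1\le n\le N-1 .
\]
These functions are Lipschitz and equal $1$ on $Z(q,2^{-N})$. We show that for $i=1,2$,
\begin{equation}\label{eq:sumenergy}
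\sum_{n\text{ closed}}\En(u_n\circ\phi_i)\le CN .
\end{equation}

Fix $i$, define $\rho$ as in Lemma~\ref{le:count}, and let $\tau=\{B:\rho(3B)\ge1\}$. This is a tree, and $|\tau|\le CN$ by that lemma. It is balanced. Indeed, if $I,I'$ were adjacent leaves with $|I'|\le|I|/4$, then the parent $B'$ of $I'$ would satisfy $3B'\subset3I$, forcing $I\in\tau$.

For a dyadic arc $B$ with children $B_0,B_1$, let $J_B$ be a child of smaller mass. Put $\Delta(B)=\log(\mu(J_B)/m_{1/4}(B))\ge0$. We have $\mu(J_B)\le2\mu(B_0)\mu(B_1)/\mu(B)$, and the product of the right-hand sides over $\tau$ telescopes to $2^{|\tau|}\prod_{I\in\partial\tau}\mu(I)$. Thus \eqref{M2} gives
\begin{equation}\label{eq:Delta}
\sum_{B\in\tau}\Delta(B)\le CN .
\end{equation}

Choose $s_B\in\phi_i(J_B)$ with $w(s_B)\ge c\mu(J_B)$, and put $t_B=\log(1/w(s_B))$. For $B\sim B'$ let
\[
D(B,B')=\sum_{n\text{ closed}}|u_n(s_B)-u_n(s_{B'})|^2 .
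\]
If $B\notin\tau$, then $B'\subset3B$ gives $D(B,B')\le|t_B-t_{B'}|^2\le C\rho(3B)^2$. By Lemma~\ref{le:count}, the edges with an endpoint outside $\tau$ contribute at most $CN$ in total.

For the remaining edges assume $t_B\ge t_{B'}$. Only levels $n\in(t_{B'}-1,t_B)$ contribute to $D(B,B')$, each at most $1$. Suppose that $n$ is closed and that
\begin{equation}\label{eq:light}
\max\big(w(s_B),\mu(J_B),\mu(J_{B'})\big)\le2^{-n-1}.
\end{equation}
Then $\phi_i(J_B)\subset Z(q_l,2^{-n})$ for some $l$ with $\eps_l\le2^{-n}$, and $\phi_i(J_{B'})\subset Z(s_{B'},2^{-n})$. These two arcs are $i$-linked, because $\dist(J_B,J_{B'})\le2\min(|J_B|,|J_{B'}|)$. The exploration left level $n$ with $v_n<R$, so $s_{B'}$ could not be appended. Hence $w(s_{B'})\le2^{K-n}$, that is, $n\le t_{B'}+K$.

On the other hand, $t_B\le\log(1/\mu(J_B))+C$. So \eqref{eq:light} fails for at most $C+\log^+(\mu(J_{B'})/\mu(J_B))$ levels $n<t_B$. Since $\mu(J_B)\ge m_{1/4}(B')$, we conclude that $D(B,B')\le C+\Delta(B')$. Now \eqref{eq:sumenergy} follows from \eqref{eq:trace} and \eqref{eq:Delta}.

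\medskip
\textbf{Step 4. Combining the levels.} By Steps 2 and 3, there is a set $\mathcal N\subset[N/4,N-1]$ of at least $N/4$ levels at which $\En(u_n\circ\phi_i)\le C_1$ for $i=1,2$. Put
\[
u=\frac1{|\mathcal N|}\sum_{n\in\mathcal N}\chi(2u_n-\tfrac12).
\]
By \eqref{eq:cover} and Lemma~\ref{le:tv}, $\int u\circ\phi_2\le1/10$ for $N\ge C'$.

There is $c_1>0$, depending only on $C_1$, with the following property. If $v\colon\TT\to[0,1]$ has $\En(v)\le C_1$, and its harmonic extension at $z$ lies in $[\frac14,\frac34]$, then $\{0<v<1\}$ has harmonic measure at least $c_1$ from $z$. By conformal invariance we may take $z=0$. If there were no such $c_1$, the compactness of $H^{1/2}\subset L^2$ would yield a non-constant indicator function of finite energy. But for such a function the inner integral in \eqref{eq:douglas} is continuous, subadditive in $t$ and not identically zero. It is therefore bounded below by a multiple of $t$ near $0$, and the energy is infinite.

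Let $U_n$ be the harmonic extension of $u_n\circ\phi_i$. The sets $\{0<u_n<1\}$ are disjoint, so at every point at most $1/c_1$ of the functions $U_n$, $n\in\mathcal N$, lie in $[\frac14,\frac34]$. Using $|\mathcal N|^{-1}\sum\chi(2U_n-\frac12)$ in Dirichlet's principle, we get $\En(u\circ\phi_i)\le4C_1/(c_1|\mathcal N|)\le C/N$.
\end{proof}

\subsection{Existence and uniqueness}

We use standard facts on univalent functions from \cite{Pom92}.

\begin{proof}[Proof of Theorem~\ref{thm:det}, first part]
Lift $\phi_i$ to $\RR$ and mollify at scale $r$. This gives smooth diffeomorphisms $\phi_i^r$. By the classical welding theorem they have a welding $(\eta^r,f^r,g^r)$ with a smooth curve. Monotonicity and Lemma~\ref{le:tv} give
\[
\int_0^1|\phi_i^r(x+t)-\phi^r_i(x)|^2\,dx\le C't^{1+\alpha}\qquad(0<t\le1),
\]
uniformly in $r$. By \eqref{eq:douglas} and dominated convergence, $\En(u\circ\phi_i^r)\to\En(u\circ\phi_i)$ as $r\to0$ for every Lipschitz $u$.

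Take $u$ from Proposition~\ref{prop:cap}, and let $r$ be small. Transport the harmonic extensions of $u\circ\phi_1^r$ and $u\circ\phi_2^r$ by $f^r$ and $g^r$. We get a continuous Sobolev function $U$ on the plane, with Dirichlet integral at most $C/N$, that equals $1$ on the continuum $\eta^r(Z(q,2^{-N}))$. The normalisation of $g^r$ implies $|\eta^r|\le2$ and $g^r(\{|z|>2\})\supset\{|\zeta|>4\}$. Since $U(\infty)\le1/8$, Harnack's inequality gives $U\le1/2$ on $\{|\zeta|>4\}$. By Gr\"otzsch's theorem, the Dirichlet integral of $(2U-1)^+$ is at least $2\pi/\ln(48/d)$, where $d$ is the diameter of the continuum. Hence
\[
\limsup_{r\to0}\ \diam\eta^r(Z(q,2^{-N}))\le C2^{-cN}\qquad(q\in\TT,\ N\ge C').
\]
By Arzel\`a--Ascoli, $\eta^r$ converges uniformly along a sequence $r\to0$ to some $\eta$ that is $c$-H\"older with constant $C'$. By the maximum principle, $f^r$ and $g^r$ converge uniformly, up to the boundary, to maps with $f\circ e=\eta\circ\phi_1$ and $g\circ e=\eta\circ\phi_2$. They are H\"older continuous because their boundary values are. The map $g$ is univalent and normalised, so $\eta$ is not constant. Hence $f$ is univalent too. The two images are disjoint, and both have boundary $\eta(\TT)$.

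Suppose $\eta(s)=\eta(t)=\zeta$ with $s\ne t$. The image under $f$ of the chord between $e(\phi_1^{-1}s)$ and $e(\phi_1^{-1}t)$ is a Jordan curve $\Sigma$ that meets $\eta(\TT)$ only at $\zeta$. One side of the chord is mapped inside $\Sigma$, whereas $g(\DD^*)$ lies outside. So $f$ maps the boundary arc on that side into $\Sigma\cap\eta(\TT)=\{\zeta\}$, which is impossible. Thus $\eta$ is a Jordan curve, and $(\eta,f,g)$ is a welding.

Any other welding differs from this one by a homeomorphism of the sphere that is conformal off $\eta(\TT)$. The boundary of a H\"older domain is conformally removable \cite{JS00}. So this homeomorphism is a M\"obius map, and by the normalisation it is the identity.
\end{proof}

\subsection{Stability}

We compare two weldings by a Cauchy integral along $\eta$, understood in the sense of Young. This needs a form of the fact that H\"older domains have boundary dimension less than $2$ \cite{SS91,JM95}. We include the proof in order to have uniform constants.

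\begin{lemma}\label{le:pvar}
There is $p_0<2$, depending only on $\alpha$ and $(A_\delta)$, such that $\|\eta\|_{p_0\text{-var}}\le C'$.
\end{lemma}

\begin{proof}
For a dyadic arc $B$ with midpoint $x$, let $z_B=(1-|B|)e(x)$ and $r_B=|B|\,|f'(z_B)|$. By Koebe's theorems, the discs $D_B$ with centre $f(z_B)$ and radius $cr_B$ are disjoint. Moreover, $r_{B'}+|f(z_B)-f(z_{B'})|\le Cr_B$ for $B\sim B'$. H\"older continuity gives $r_B\le C'|B|^c$. Together with $\diam\eta\ge1$ and the distortion theorem, it also gives $r_\TT\ge c'$.

Let $\TT=B_0\supset\dots\supset B_n=B$ be the ancestors of $B$, and let $t_m=\sum_{l=m}^nr_{B_l}$. The ratios $t_m/t_{m+1}$ are bounded by $C$, and their product is at least $c'2^{cn}$. So at least $cn-C'$ indices $m$ have $r_{B_m}\ge ct_m$. For these, $D_B\subset\lambda D_{B_m}$, with $\lambda\le C$. Therefore $S=\sum_{B'}1_{\lambda D_{B'}}$ is at least $cn-C'$ on $D_B$.

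Let $M$ be the uncentred maximal operator. For $\psi\ge0$ we have $\int S\psi\le\lambda^2\int_{|\zeta|\le2}M\psi$. By duality, $\|S\|_{L^m}\le Cm$ for all $m\ge2$, so $\{S\ge t\}$ has area at most $Ce^{-ct}$. It follows that $\sum_{|B|=2^{-n}}r_B^2\le C'2^{-cn}$. By H\"older's inequality, the same bound holds, with a smaller $c$, for $\sum r_B^{p_0}$ and some $p_0<2$.

Let $F_n$ be the closed polygon that takes the value $f(z_B)$ at the midpoint of $B$, for $|B|=2^{-n}$. Then $F_n\to f\circ e$, and $\|F_{n+1}-F_n\|_{p_0\text{-var}}^{p_0}\le C\sum_{|B|=2^{-n}}r_B^{p_0}$. Summing over $n$ completes the proof, as the $p_0$-variation does not depend on the parametrisation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}, second part]
Let $\eps=\max_i\|\phi_i-\tilde\phi_i\|_\infty$. The boundary values of $\tilde f\circ f^{-1}$ and $\tilde g\circ g^{-1}$ at $\eta(s)$ are $y_1(s)$ and $y_2(s)$, where $y_i=\tilde\eta\circ\tilde\phi_i\circ\phi_i^{-1}$. For $\zeta\in g(\DD^*)$, Cauchy's formula on the two sides gives
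\begin{equation}\label{eq:cauchy}
\tilde g(g^{-1}(\zeta))-\zeta=\frac1{2\pi i}\int_\TT\frac{y_1(s)-y_2(s)}{\eta(s)-\zeta}\,d\eta(s).
\end{equation}
To justify this, apply the formula on the images of circles $|z|=r$ and let $r\to1$. The restrictions of $f,\tilde f,g,\tilde g$ to these circles converge uniformly. They have bounded $p_0$-variation, by Lemma~\ref{le:pvar} and the Poisson formula. Hence the Young integrals converge \cite[Chapter~6]{FV10}.

We have $\|y_1-y_2\|_\infty\le C'\eps^c$ and $\|y_1-y_2\|_{p_0\text{-var}}\le C'$. By interpolation, $\|y_1-y_2\|_{2\text{-var}}\le C'\eps^c$. Take $\zeta=g(z)$ with $|z|=1+r\le2$, so that $\dist(\zeta,\eta(\TT))\ge cr^2$ by Koebe's theorems. Since $1/p_0+1/2>1$, Young's inequality applied to \eqref{eq:cauchy} gives $|\tilde g(z)-g(z)|\le C'\eps^cr^{-4}$. On the unit circle we thus have
\[
|\tilde g-g|\le C'(r^c+\eps^cr^{-4})\qquad(0<r\le1).
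\]
Optimising in $r$, and using $\eta\circ\phi_2=g\circ e$, we get $\|\eta-\tilde\eta\|_\infty\le C'\eps^c$. Interpolating with the uniform H\"older and $p_0$-variation bounds proves the theorem, for $p\in(p_0,2)$ and $\beta$ small enough.
\end{proof}

\section{Continuity of SLE loops in $\kappa$ and $t$}

The probabilistic input concerns a single field. It is proved in Section~\ref{sec:gmc}.

\begin{proposition}\label{prop:gmc}
Let $\gamma_+<2$. There are deterministic $\alpha$ and $(A_\delta)$ such that, for almost every $h$, there are finite $(a_\delta)$ and $C'$ with the following property. All the maps $\phi^h_\gamma$, $\gamma\in[0,\gamma_+]$, are multi-point H\"older homeomorphisms with these data, and
\[
\|\phi^h_\gamma-\phi^h_{\tilde\gamma}\|_\infty\le C'|\gamma-\tilde\gamma|^{\alpha/5}\qquad(\gamma,\tilde\gamma\in[0,\gamma_+]).
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:sle} and~\ref{thm:pathwise}]
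Let $\mathcal H$ be the set of fields for which the conclusion of Proposition~\ref{prop:gmc} holds for all rational $\gamma_+<2$. Post-composition with a $\Lambda$-bi-Lipschitz map changes every mass by a factor of at most $\Lambda$. It therefore preserves \eqref{M1} and \eqref{M2}, after adding $2\log_2\Lambda$ to $A_\delta$ and $a_\delta$. So for $h_1,h_2\in\mathcal H$, all the maps in Theorem~\ref{thm:pathwise} are multi-point H\"older with common data, of which only $(a_\delta)$ depends on the fields. Moreover,
\[
\|\omega\circ\phi^h_\gamma-\tilde\omega\circ\phi^h_{\tilde\gamma}\|_\infty\le\|\omega-\tilde\omega\|_\infty+\Lambda\|\phi^h_\gamma-\phi^h_{\tilde\gamma}\|_\infty .
\]
Theorem~\ref{thm:pathwise} now follows from Theorem~\ref{thm:det}. For Theorem~\ref{thm:sle}, take $\gamma_1=\gamma_2=\sqrt\kappa$ and $\omega(s)=s+\theta$.
\end{proof}

\section{Proof of Proposition~\ref{prop:gmc}}\label{sec:gmc}

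We now use natural logarithms, also in $L$ and $\TV$; this only changes constants. Write $b=\gamma/2$ and $b_+=\gamma_+/2\in(0,1)$, and index the measures by $b$. Suprema and infima in $b$ are over $[0,b_+]$. Fix $p$ with $1<p<\min(2,b_+^{-2})$. Constants $C$ are deterministic and may depend on $b_+$, $p$ and $\delta$. For background on the free field and GMC we refer to \cite{BP}.

It is convenient to add to $h$ an independent centred Gaussian constant of variance $2\ln2$. This does not change $\phi^h_\gamma$.

\subsection{Moments, uniformly in the parameter}

The following argument is that of Biggins \cite{Big92}.

\begin{lemma}\label{le:gmc}
The measures $\mu_b$, $b\in[0,1)$, have a weakly continuous version. For every continuous function $\varphi$, the map $b\mapsto\mu_b(\varphi)$ is almost surely $C^1$, and
\[
\ex\sup_b\big(|\mu_b(\varphi)|+|\partial_b\mu_b(\varphi)|\big)^p\le C\|\varphi\|_\infty^p .
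\]
\end{lemma}

\begin{proof}
For $|x|\le1/2$ the covariance of $h$ is
\[
-2\ln|\sin\pi x|=\int_0^{1/2}(t-|x|)^+\frac{2\pi^2}{\sin^2\pi t}\,dt .
\]
Splitting the integral dyadically gives $h=\sum_{n\ge1}X_n$, with independent continuous stationary fields $X_n$ that have range of dependence $2^{-n}$. The variance of $X_1+\dots+X_n$ is $v_n=2n\ln2+O(1)$. For complex $b$ let
\[
M_n(b)=\int\varphi\,e^{b(X_1+\dots+X_n)-b^2v_n/2}\,dx .
\]
For real $b$ this converges to $\mu_b(\varphi)$, up to a deterministic factor $e^{\mathrm{const}\cdot b^2}$.

Split $M_{n+1}-M_n$ over the dyadic arcs of length $2^{-n-1}$. Given $X_1,\dots,X_n$, the terms are centred, the even ones are independent, and so are the odd ones. The von Bahr--Esseen inequality \cite{vBE65} gives
\[
\ex|M_{n+1}(b)-M_n(b)|^p\le C\|\varphi\|_\infty^p\,2^{n(1-p+p^2(\operatorname{Re}b)^2-p\operatorname{Re}(b^2))}.
\]
For real $b$ the exponent is $-n(p-1)(1-pb^2)$. So the decay is geometric, uniformly in a complex neighbourhood of $[0,b_+]$. By Cauchy's formula, $M_n$ and $\partial_bM_n$ converge uniformly on $[0,b_+]$, almost surely and in $L^p$. A countable dense set of functions $\varphi$ yields the continuous version.
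\end{proof}

\subsection{Decoupling}

Let $h_I$ be the average of $h$ over the arc $I$, and put
\[
Y_b(I)=|I|^{1+b^2}e^{bh_I},\qquad\xi_b(I)=\mu_b(I)/Y_b(I).
\]
Call a non-negative random variable $T$, attached to a family of $k$ arcs, \emph{tame} if $\ex T^r\le C_r^k$ for all $r\ge1$, uniformly in the family. A product of boundedly many tame variables is tame, and so is a sum of $C^k$ of them. If $X$ is centred Gaussian with variance at most $Ck$, then $e^{|X|}$ is tame.

View $h$ as the boundary trace of the free boundary Gaussian free field on the half-cylinder. Let $J_1,\dots,J_k$ be arcs with disjoint interiors, and let $D_j$ be the half-disc with diameter $J_j$. By the Markov property,
\[
h=\mathfrak h+\sum_jh^j ,
\]
where $\mathfrak h$ is harmonic in each $D_j$, with Neumann condition on $J_j$. The $h^j$ are rescaled independent copies of the field $h^\circ$ on the unit half-disc that is free on $(-1,1)$ and zero on the semicircle. They are independent of $\mathfrak h$ modulo constants.

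Let $\mu_b^\circ$ be the chaos of $h^\circ$. On the interior of $J_j$, the measure $\mu_b$ equals $(|J_j|/2)^{1+b^2}e^{b\mathfrak h}$ times the affine image of the $j$th copy of $\mu_b^\circ$. This holds for rational $b$. It provides a weakly continuous version of $\mu_b^\circ$, and then holds for all $b$.

Fix $\lambda\in[\frac12,1)$. Let $M_j^\pm$ be the $j$th copies of
\[
M^+=\sup_b\mu_b^\circ([-\lambda,\lambda]),\qquad M^-=\inf_b\mu_b^\circ((-\tfrac12,\tfrac12)),
\]
and let $O_j=\sup_{\lambda J_j}|\mathfrak h-h_{J_j}|+|h_{\lambda J_j}-h_{J_j}|$. Then, for all $b$,
\begin{equation}\label{eq:xi}
\xi_b(\lambda J_j)\le C_\lambda M_j^+e^{O_j},\qquad\xi_b(J_j)\ge C^{-1}M_j^-e^{-O_j}.
\end{equation}

\begin{lemma}\label{le:markov}
The variable $\exp\sum_jO_j$ is tame, $M^+$ has a finite $p$th moment, and $M^-$ has all negative moments.
\end{lemma}

\begin{proof}
By scaling, $\ex O_j\le C_\lambda$. For a deterministic function $F$ in place of $h$, interior estimates and the trace inequality give $O_j(F)\le C_\lambda\|\nabla F\|_{L^2(D_j)}$. The half-discs are disjoint, so $\sum O_j$ is $C_\lambda\sqrt k$-Lipschitz for the Cameron--Martin norm. The first claim follows from Gaussian concentration.

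The second claim follows from Lemma~\ref{le:gmc} with a slightly larger $p$ and H\"older's inequality, because $\sup_{\lambda J_1}|\mathfrak h|$ has Gaussian tails.

For the third we adapt the argument of \cite{Mol96}. Use the Markov property of $h^\circ$ in two disjoint half-discs with diameters in $(-\frac12,\frac12)$. It gives
\[
M^-\ge W\max(M_1,M_2),
\]
where $M_1,M_2,W$ are independent, the $M_i$ are copies of $M^-$, and $W\le1$ has all negative moments. The same holds if the infimum is restricted to a subinterval of parameters. So each such infimum vanishes with probability $0$ or $1$. For a fixed $b$ the mass has positive mean, and it is lower semicontinuous in $b$. Hence every $b$ has a neighbourhood for which this probability is $0$, and by compactness $M^->0$ almost surely.

Finally, for $r,t,\eps>0$, the quantity $a_\eps=\ex(M^-+\eps)^{-r}$ satisfies
\[
a_\eps\le\ex W^{-r}\cdot\big(t^{-r}+\pr(M^-\le t)\,a_\eps\big).
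\]
Choose $t$ with $\ex W^{-r}\cdot\pr(M^-\le t)\le1/2$, and let $\eps\to0$.
\end{proof}

Let $m^*_{\delta,b}(G)$ be the infimum of $\mu_b(J)$ over arcs $J\subset6G$ of length $\delta|G|$.

\begin{lemma}\label{le:negative}
Let $\mathcal G$ consist of $k$ arcs with disjoint interiors, or of $k$ distinct dyadic arcs. Then $\sup_b\prod_{G\in\mathcal G}Y_b(G)/m^*_{\delta,b}(G)$ is tame.
\end{lemma}

\begin{proof}
In both cases the family is sparse: for every $x$ and $r$, at most $C$ arcs $G\in\mathcal G$ have $x\in6G$ and $|G|\in[r,2r]$. Cut each $6G$ into at most $C$ arcs with lengths between $\delta|G|/4$ and $\delta|G|/2$. Every arc in the definition of $m^*$ contains one of them. There are at most $C^k$ ways to choose one piece $J_G$ for each $G$, so it suffices to treat $\prod Y_b(G)/\mu_b(J_G)$ for a fixed choice.

For a function $F$ on $\TT$, sparseness gives
\[
\sum_G|F_G-F_{J_G}|^2\le C\sum_G\frac1{|G|^2}\iint_{6G\times6G}|F(x)-F(y)|^2\,dx\,dy\le C\En(F).
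\]
The Cameron--Martin norm of $h$ modulo constants is a multiple of $\En^{1/2}$. So $\sum_G(h_G-h_{J_G})$ has variance at most $Ck$, and $\sup_b\prod Y_b(G)/Y_b(J_G)$ is tame.

The arcs $J_G$ may overlap. Their endpoints cut $\TT$ into at most $2k$ arcs $A$. For $A\subset J=J_G$ put $\pi_{A,J}=|A|/|J|$. Since $h_J=\sum_A\pi_{A,J}h_A$, concavity of the logarithm gives
\[
\ln\xi_b(J)\ge\sum_{A\subset J}\pi_{A,J}\big(\ln\xi_b(A)+b^2\ln\pi_{A,J}\big).
\]
By sparseness, $\sum_{G:\,J_G\supset A}\pi_{A,J_G}(1+|\ln\pi_{A,J_G}|)\le C$ for every $A$. Therefore
\[
\prod_G\xi_b(J_G)^{-1}\le C^k\prod_A\big(1\vee\xi_b(A)^{-1}\big)^C .
\]
The supremum over $b$ of the right-hand side is tame, by \eqref{eq:xi} and Lemma~\ref{le:markov} applied to the arcs $A$.
\end{proof}

\begin{lemma}\label{le:var}
For a $\delta$-configuration, $S=\sum_j(h_{I_j}-h_{G_j})$ has variance at most $2L+Ck$.
\end{lemma}

\begin{proof}
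Let $v$ rise linearly from $0$ to $1$ on each $I_j$, and fall linearly back to $0$ on each $G_j$. Then $S=(h,v')$, and in Fourier series one sees that $\Var S=2\pi\En(v)$.

Given $t$, call an arc $A$ of the configuration short if $|A|\le t$, and long otherwise. Let $n(t)$ be the number of long arcs followed by a short one. The set of $x$ for which $[x,x+t]$ meets a short arc has measure at most $t\,n(t)+\sum_{\text{short}}|A|$, and there we use $|v(x+t)-v(x)|\le1$. Elsewhere we use the Cauchy--Schwarz inequality. This gives
\[
\int_\TT|v(x+t)-v(x)|^2\,dx\le t\,n(t)+\sum_{\text{short}}|A|+t^2\sum_{\text{long}}\frac1{|A|}.
\]
Integrate against $2\,dt/t^2$. By \eqref{eq:douglas}, $\Var S\le\TV(|A|)+8k$. Finally, for a $\delta$-configuration,
\begin{equation}\label{eq:TVL}
2L\le\TV(|A|)\le2L+Ck ,
\end{equation}
which proves the lemma.
\end{proof}

\subsection{Main proof}

\textbf{Step 1. One configuration.} For a $\delta$-configuration let
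\[
\Pi=\sup_b\prod_j\frac{\mu_b(I_j)}{m^*_{\delta,b}(G_j)} .
\]
We show that there is $\alpha\in(0,1)$, independent of $\delta$, with
\begin{equation}\label{eq:moment}
\ex\,\Pi^p\le C^ke^{-(1+2p\alpha)L}.
\end{equation}
Use the Markov property with the arcs $J_j=(1+\delta)I_j$, which have disjoint interiors, and with $\lambda=1/(1+\delta)$. In the notation of Lemma~\ref{le:var}, write $S=S'+\sum_j(h^j,v')$ with $S'=(\mathfrak h,v')$. We have $|v'|\le1/(\delta|I_j|)$ on $J_j$, so the independent terms $(h^j,v')$ have bounded variance. The variable $S'$ is independent of the $M_j^+$, and $\Var S'\le\Var S$. By \eqref{eq:xi} and Lemmas~\ref{le:markov} and~\ref{le:negative},
\[
\Pi\le T\cdot\prod_jM_j^+\cdot\sup_be^{bS'-(1+b^2)L}
\]
with $T$ tame.

Take $p'\in(p,\min(2,b_+^{-2}))$, and restrict $b$ to a subinterval $[b_0,b_1]$. There $e^{bS'}\le e^{b_0S'}+e^{b_1S'}$, and recall that $L\ge-Ck$. H\"older's inequality, independence and Lemma~\ref{le:var} bound the $L^p$ norm of the right-hand side by
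\[
C^k\exp\big(-(1+b_0^2-p'b_1^2)L\big).
\]
For $p'=p$ and $b_0=b_1=b$, we have
\[
p(1+b_0^2-p'b_1^2)=1+(p-1)(1-pb^2)\ge1+(p-1)(1-pb_+^2)>1 .
\]
Taking $p'$ close to $p$ and covering $[0,b_+]$ by finitely many short intervals proves \eqref{eq:moment}.

\medskip
\textbf{Step 2. Condition \eqref{M1}.} Call a $\delta$-configuration a \emph{grid configuration} if the endpoints of each $I_j$ are multiples of some power of $2$ that is at least $\delta|I_j|/20$. Number its arcs so that $G_k$ is a longest gap. Then $|G_k|\ge1/(Ck)$.

Prescribe all $2k$ lengths up to a factor $2$. There are at most $C/|I_1|$ choices for $I_1$, and given $I_j$ there are at most $C|G_j|/|I_{j+1}|$ choices for $I_{j+1}$. So there are at most $C^ke^L$ grid configurations with these lengths. By \eqref{eq:TVL}, the sum of $e^{-p\alpha L}$ over all choices of dyadic lengths is at most $C^k$: choose $|G_k|$ first, and then the successive ratios. With \eqref{eq:moment} we obtain
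\[
\sum_{\text{grid configurations of size }k}\ex(\Pi e^{\alpha L})^p\le C^k .
\]
Multiply by $(2C)^{-k}$ and sum over $k$. It follows that almost surely there is $a<\infty$ with $\Pi e^{\alpha L}\le e^aC^k$ for all grid configurations.

Given an arbitrary $\delta$-configuration, enlarge each $I_j$ to the nearest points of the dyadic grid whose mesh lies in $(\delta|I_j|/20,\delta|I_j|/10]$. Each gap loses at most a tenth of its length at each end. The result is a grid configuration for $\delta/2$. Its length differs from $L$ by at most $Ck$, and its gaps satisfy $3G_j\subset6\tilde G_j$ and $|\tilde G_j|\le|G_j|$. So the bound for $\delta/2$ gives \eqref{M1} for all $\mu_b$. It suffices to do this for $\delta=2^{-n}$, $n\ge1$, since the conditions become stronger as $\delta$ decreases.

The case $k=1$ shows that no $\mu_b$ has an atom, and $M^->0$ shows that all of them have full support. So the maps $\phi^h_\gamma$ are homeomorphisms. Normalising the total mass does not affect \eqref{M1}.

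\medskip
\textbf{Step 3. Condition \eqref{M2}.} Let $\tau$ be a balanced tree with $k$ elements. If $B$ has children $B_0,B_1$, then $Y_b(B_0)Y_b(B_1)\le Y_b(B)^2$. Multiplying over $\tau$ gives $\prod_{\partial\tau}Y_b(I)\le Y_b(\TT)\prod_\tau Y_b(B)$. By Lemma~\ref{le:negative},
\[
\Pi_\tau:=\sup_b\frac{\prod_{I\in\partial\tau}\mu_b(I)}{\prod_{B\in\tau}m^*_{\delta,b}(B)}\le T\sup_b\prod_{I\in\partial\tau}\xi_b(I)
\]
with $T$ tame. Split the leaves into three classes, none of which contains two adjacent leaves. Since $\tau$ is balanced, the arcs $\frac32I$ of one class have disjoint interiors. By \eqref{eq:xi} and Lemma~\ref{le:markov}, the supremum of the product over one class has mean at most $C^k$. H\"older's inequality gives $\ex\,\Pi_\tau^{1/4}\le C^k$.

There are at most $4^k$ trees with $k$ elements. As in Step 2, we get $\Pi_\tau\le e^aC^k$ for all balanced trees, with an almost surely finite $a$. Normalising the total mass changes $a$ by at most $\sup_b|\ln\mu_b(\TT)|<\infty$. This proves \eqref{M2}.

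\medskip
\textbf{Step 4. Dependence on $\gamma$.} Apply Lemma~\ref{le:gmc} to the functions $e(nx)$, $n\in\mathbb Z$. By the Borel--Cantelli lemma, the $n$th Fourier coefficient of $\mu_b/\mu_b(\TT)$ is almost surely Lipschitz in $b$ with constant $C'(1+n^2)$, for all $n$. Approximate the indicator of an arc by a smooth function at scale $r$, and use the uniform H\"older bound of Lemma~\ref{le:tv}. We obtain
\[
\|\phi^h_\gamma-\phi^h_{\tilde\gamma}\|_\infty\le C'\big(r^\alpha+r^{-4}|\gamma-\tilde\gamma|\big).
\]
The choice $r=|\gamma-\tilde\gamma|^{1/5}$ completes the proof of Proposition~\ref{prop:gmc}.\qed

\end{document}
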